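\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\Cd}{\mathcal{C}^{\dagger}(S)}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\widetilde{S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\begin{document}

\title{Unicorn curves and the boundary of the fine curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We identify the Gromov boundary of the fine curve graph of a closed oriented surface with the space of ending foliations, in which continua take the place of leaf segments. It follows that every homeomorphism with unbounded orbits in this graph preserves one or two such foliations.
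\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed connected oriented surface of positive genus. The vertices of the \emph{fine curve graph} $\Cd$ are the essential simple closed curves on $S$, with no identification of isotopic curves. Two of them span an edge if they are disjoint or, when $S$ is the torus, if they have at most one common point. Bowden, Hensel and Webb \cite{BHW22} showed that $\Cd$ is Gromov hyperbolic. They relied on a uniform hyperbolicity theorem of Rasmussen \cite{Ras}, whose method goes back to the unicorn paths of Hensel, Przytycki and Webb \cite{HPW}. The action of $\Homeo(S)$ on $\Cd$ has since become a tool for studying quasimorphisms and surface dynamics. Here we determine the boundary of this graph.

\begin{theorem}\label{thm:main}
The Gromov boundary $\partial\Cd$ is $\Homeo(S)$--equivariantly homeomorphic to the space of ending foliations on $S$.
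\end{theorem}

To define ending foliations, give $S$ a metric of constant curvature, and let $q\colon\St\to S$ be the universal cover, with deck group $G$. By a \emph{continuum} we always mean a nonempty compact connected subset of $\St$. It is \emph{essential} if $q$ is not injective on it. Continua $X,Y$ are \emph{compatible} if $X$ meets $gY$ for at most one $g\in G$, and $X$ \emph{misses} $Y$ if it meets $gY$ for no $g\in G$. A family $\F$ of continua is \emph{filling} if:
\begin{enumerate}[(F1)]
\item any two members, equal or not, are compatible, and subcontinua of members are members;
\item there are members of arbitrarily large diameter;
\item for each $R$ there is $R'$ such that no member of diameter $\geq R'$ misses an essential continuum of diameter $\leq R$.
\end{enumerate}
An \emph{ending foliation} is a filling family that is maximal under inclusion. Families $\F_n$ \emph{converge} to an ending foliation $\F$ if every Hausdorff limit of continua $X_j\in\F_{n_j}$, with $n_j\to\infty$, belongs to $\F$. We will see that the same rule describes the convergence of curves to the boundary, if a curve is represented by the family of subarcs of its lifts.

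For example, the leaf segments of an irrational linear foliation of the torus form an ending foliation, and those of a minimal filling geodesic lamination form a filling family. The name is justified in general by the following.

\begin{theorem}\label{thm:leaves}
Each filling family lies in a unique ending foliation, which consists of the continua compatible with all its members. Each ending foliation $\F$ is closed in the Hausdorff topology, and there is a $G$--invariant partition of $\St$ into \emph{leaves} such that $\F$ is the family of all continua contained in a leaf. Every point lies in members of arbitrarily large diameter, and no leaf is preserved by a nontrivial element of $G$.
\end{theorem}

The boundary of the ordinary curve graph was identified with the space of ending laminations by Klarreich \cite{Kla}. Other proofs are due to Hamenst\"adt \cite{Ham} and to Pho-On \cite{Pho}, who used infinite unicorn paths. The problem for $\Cd$ was taken up by Bowden, Hensel and Webb in \cite{BHW24}. They attach boundary points to certain foliations and laminations, and study the stabilisers of these points and the topology near them. Long and Tan \cite{LT} proved that $\partial\Cd$ is path connected. To our knowledge there was no description of an arbitrary boundary point, and topological foliations cannot supply one (Remark~\ref{rem:wild}). Families of continua were used in place of foliations by Artigue \cite{Art}, in the study of continuum-wise expansive homeomorphisms.

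Our proof starts from a variant of unicorn paths that needs no minimal position (Section~\ref{sec:unicorn}). We grow two loops from a common point, and stop when their union first contains an essential curve. Combined with a bound on distance in terms of diameter in $\St$ (Section~\ref{sec:short}), this relates Gromov products to compatibility. The second ingredient is a planar counting argument, which shows that the property of being filling passes to disjoint continua (Section~\ref{sec:filling}). Theorems~\ref{thm:main} and~\ref{thm:leaves} follow in Section~\ref{sec:boundary}. In Section~\ref{sec:dynamics} we deduce an analogue of Thurston's invariant foliations for homeomorphisms themselves, with no isotopy allowed.

\begin{theorem}\label{thm:dynamics}
Let $f\in\Homeo(S)$, and let $\tilde f$ be a lift to $\St$.
\begin{enumerate}[(i)]
\item If $f$ is parabolic on $\Cd$, then it preserves exactly one ending foliation.
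\item If $f$ is loxodromic on $\Cd$, then it preserves exactly two, $\F^s$ and $\F^u$. As $n\to+\infty$, we have $\diam\tilde f^{n}(Z)\to\infty$ for every continuum $Z\notin\F^s$, and $\diam\tilde f^{-n}(Z)\to\infty$ for every continuum $Z\notin\F^u$.
\end{enumerate}
A subgroup of $\Homeo(S)$ with unbounded orbits in $\Cd$ either contains a nonabelian free group or has a subgroup of index $\leq2$ preserving an ending foliation.
\end{theorem}

Part (ii) applies to every homeomorphism isotopic to a pseudo-Anosov map relative to a finite invariant set. It also applies to every isotopically trivial torus homeomorphism whose rotation set has nonempty interior \cite{BHMMW}.

\section{Preliminaries}

All \emph{curves} are simple, closed and essential. We write $d$ for the metric on $\Cd$, fix a simple closed geodesic $o$, and write $(\alpha|\beta)$ for the Gromov product based at $o$. It differs by a bounded amount from the distance between $o$ and any geodesic $\alpha\beta$. Unless other parameters are named, bounds depend only on $S$ and $o$. The boundary $\partial\Cd$ is defined by sequences with $(\alpha_n|\alpha_m)\to\infty$.

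An arc, curve or graph is \emph{polygonal} if it is piecewise geodesic. Every curve has polygonal \emph{parallel copies}, disjoint from it and arbitrarily close to it, on either side. By pushing a finger out of a parallel copy we see that a polygonal arc disjoint from a curve $\alpha$ extends to a polygonal curve disjoint from $\alpha$.

Up to homeomorphism, $S$ contains only finitely many graphs with at most $k$ edges. Since $\Cd$ is connected, the distance between two curves in such a graph is bounded in terms of $k$. The same then holds for two curves with at most $k$ common points.

A \emph{period} of a curve is a path in $\St$ that covers it once. The \emph{size} of the curve is the infimum of the diameters of its periods. Every period has diameter at most twice the size. A curve and a continuum $X$ \emph{miss} each other if the curve is disjoint from $q(X)$. Missing a given curve or continuum, and being inessential, persist when $X$ is replaced by a small neighbourhood.

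\begin{lemma}\label{lem:basic}
Let $X,Y$ be continua.
\begin{enumerate}[(i)]
\item If $\diam X>2r$ and $x\in X$, then $x$ lies in a subcontinuum of $X$ of diameter $\geq r$ contained in the closed ball of radius $r$ about $x$.
\item For all $k,R,L$ there is $L'$ such that if $\diam X\geq L'$ and $X$ is compatible with continua $Z_1,\ldots,Z_k$ of diameter $\leq R$, then some subcontinuum of $X$ of diameter $\geq L$ misses all $Z_i$.
\item If $X$ is essential, then every neighbourhood of $X$ contains a period of a polygonal curve.
\item If $X$ is inessential, then some curve misses $X$. If $Y$ is also inessential and misses $X$, then some curve misses both.
\item If $x,y$ are incompatible inessential polygonal arcs in $\St$, then there is a curve of size $\leq\diam x+\diam y$ that is the union of a subarc of $q(x)$ and a subarc of $q(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the component of $x$ in the intersection of $X$ with the ball. By the boundary bumping theorem it reaches the boundary circle.

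For (ii), fix $x_0\in X$. The distance from $x_0$ takes on $X$ all values in $[0,L'/2]$. At most $k$ translates of the $Z_i$ meet $X$, and on each of them this function takes values in an interval of length $R$. So for large $L'$ some point of $X$ is at distance $>L$ from these translates, and (i) applies.

For (iii), join two distinct points of one $G$--orbit by a polygonal arc in the neighbourhood. A minimal subarc with distinct endpoints in one orbit is a period.

For (iv), note that a compact subsurface of $S$ in which every loop is null-homotopic in $S$ lies in a disjoint union of discs. The complement of these discs contains a nonseparating curve. Apply this to a small neighbourhood of $q(X)$ or of $q(X\cup Y)$.

For (v), take a minimal subarc of $y$ joining two distinct translates of $x$. Its interior meets no translate of $x$. Close up its projection along $q(x)$.
\end{proof}

\section{Unicorn paths}\label{sec:unicorn}

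A polygonal graph in $S$ is \emph{trivial} if it contains no curve. A connected graph is trivial if and only if it lifts homeomorphically to $\St$.

\begin{defin}
Let $a,b$ be polygonal curves through a point $p$, parametrised by $[0,1]$ as loops based at $p$. They may overlap. For $s<0$ put $a[0,s]=b[0,s]=\{p\}$. A pair $(s,t)$ is \emph{critical} if $a[0,s]\cup b[0,t]$ is not trivial, but $a[0,s']\cup b[0,t']$ is trivial for all $s'<s$ and $t'<t$. A curve contained in $a[0,s]\cup b[0,t]$ for a critical pair $(s,t)$ is a \emph{unicorn curve}. We denote the set of unicorn curves by $\U(a,b)$.
\end{defin}

The pairs $(1,0)$ and $(0,1)$ are critical, so that $a,b\in\U(a,b)$.

\begin{prop}\label{prop:close}
The Hausdorff distance between $\U(a,b)$ and any geodesic $ab$ in $\Cd$ is bounded.
\end{prop}

Similar statements for bicorn curves are due to Przytycki and Sisto \cite{PS} and, for nonseparating ones, to Rasmussen \cite{Ras}. The proof below adapts the slim triangle lemma of \cite{HPW}, and the passage from arcs to curves made there. We begin with two lemmas.

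\begin{lemma}\label{lem:edges}
There is $h$ such that if a polygonal graph $\Gamma$ becomes trivial after deleting at most three open edges, then any two curves in $\Gamma$ are at distance $\leq h$.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:basic}(iv), some nonseparating curve $\gamma$ is disjoint from the trivial subgraph. Choose it transverse to the deleted edges, with as few crossings as possible. Suppose that it crosses one edge twice, and take two crossings consecutive along that edge. Cutting and pasting along the segment between them gives one or two simple closed curves, with fewer crossings, whose classes in $H_1(S;\mathbb Z/2)$ add up to $[\gamma]\neq0$. One of them is nonseparating, a contradiction. So every curve in $\Gamma$ meets $\gamma$ in at most three points.
\end{proof}

\begin{lemma}\label{lem:slim}
Let $a,b,e$ be polygonal curves, parametrised as loops at $p$, and let $c\in\U(a,b)$.
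\begin{enumerate}[(i)]
\item The curve $c$ is joined to $a$ by a sequence in $\U(a,b)$ with steps of length $\leq h$.
\item There is $c^*\in\U(a,e)\cup\U(e,b)$ with $d(c,c^*)\leq h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(s,t)$ be a critical pair for $c$. Subdivide the graph $a\cup b\cup e$ so that $p,a(s),b(t)$ are vertices. Let $a_i$ be the union of the first $i$ edges of $a$, with $a_0=a_{-1}=\{p\}$, and define $b_j,e_k$ likewise. There are $i,j$ such that $c\subset a_i\cup b_j$ and $a_{i-1}\cup b_{j-1}$ is trivial. Adding a proper initial part of an edge creates no cycle. Hence, if $a_l\cup b_k$ is not trivial and $a_l\cup b_{k-1}$ is, then every curve in $a_l\cup b_k$ is a unicorn curve.

(i) For each $l$, let $k(l)\geq0$ be minimal such that $a_l\cup b_{k(l)}$ contains a curve $c_l$. The $c_l$ are unicorn curves, the first is $b$ and the last is $a$. Since $k(l+1)\leq k(l)$, both $c_l$ and $c_{l+1}$ lie in $a_{l+1}\cup b_{k(l)}$. This graph is obtained from the trivial graph $a_l\cup b_{k(l)-1}$ by adding at most two edges, so $d(c_l,c_{l+1})\leq h$ by Lemma~\ref{lem:edges}. Similarly, $c$ and $c_i$ lie in $a_i\cup b_j$, so $d(c,c_i)\leq h$.

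(ii) Let $k\geq1$ be minimal such that $\Gamma=a_{i-1}\cup b_{j-1}\cup e_k$ is not trivial. Suppose that $a_{i-1}\cup e_k$ and $b_{j-1}\cup e_k$ are both trivial, and lift the three paths from a common lift of $p$. Then $q$ is injective on the union of any two of the lifts, hence on the union of all three. This makes $\Gamma$ trivial, a contradiction. So one of the two graphs, say $a_{i-1}\cup e_k$, contains a curve $c^*$, and $c^*\in\U(a,e)$ by the minimality of $k$. Both $c$ and $c^*$ lie in $a_i\cup b_j\cup e_k$, and Lemma~\ref{lem:edges} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
We use Bowditch's criterion \cite[Prop~3.1]{Bow}. Suppose that to any vertices $x,y$ of a connected graph we assign a connected subgraph $L(x,y)$ containing them. Suppose that $L(x,y)$ lies in the $k$--neighbourhood of $L(x,z)\cup L(z,y)$ for all $z$, and that it has diameter $\leq k$ when $x,y$ are equal or adjacent. Then the Hausdorff distance between $L(x,y)$ and any geodesic $xy$ is bounded in terms of $k$.

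Let $\mathcal P$ be the graph whose vertices are the polygonal curves, adjacent when they have at most one common point. The inclusion of vertex sets is a quasi-isometry $\mathcal P\to\Cd$. Indeed, adjacent vertices of $\Cd$ can be approximated by adjacent vertices of $\mathcal P$, and two close approximations of one curve are disjoint from a common parallel copy. By the Morse lemma, we may work in $\mathcal P$.

For each polygonal curve $c$, choose a polygonal curve $\hat c$ parametrised as a loop at $p$, equal to $c$ if $p\in c$ and disjoint from $c$ otherwise. We can assume $a\neq b$, and choose $\hat a,\hat b$ to have the given parametrisations. Let $L(c,c')$ be a bounded neighbourhood of $\U(\hat c,\hat c')$. By Lemma~\ref{lem:slim} we can choose its radius so that it is connected and contains $c,c'$, and the first condition holds.

Suppose that $c,c'$ are equal or adjacent. The point $p$ lies in the closure of a component of $S-(c\cup c')$, and a parallel copy of $c$ or $c'$ passes through that component. Pushing a finger to $p$, we get a polygonal curve $e$ through $p$ meeting $c\cup c'$ in at most three points. A curve in $\hat c\cup e$ either meets $c$ in at most three points, or lies together with $c$ in a graph with boundedly many edges. So $\U(\hat c,e)$ stays at bounded distance from $c$, and likewise $\U(e,\hat c')$ from $c'$. By Lemma~\ref{lem:slim}(ii), the diameter of $\U(\hat c,\hat c')$ is bounded. None of these bounds depends on $p$.
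\end{proof}

\begin{cor}\label{cor:geodesics}
There is $K$ such that the following hold for all curves $\alpha,\beta$.
\begin{enumerate}[(i)]
\item If a curve $c$ is the union of two polygonal arcs $x,y$ with disjoint interiors, where $x\cap\alpha=y\cap\beta=\emptyset$, then $c$ is at distance $\leq K$ from any geodesic $\alpha\beta$.
\item If $\alpha,\beta$ miss a continuum $X$, then $(\alpha|\beta)\geq d(o,c)-K$ for some curve $c$ missing $X$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), extend $x,y$ to polygonal curves $a,b$ disjoint from $\alpha,\beta$, respectively. Parametrise them from a common endpoint of $x$ and $y$, so that these arcs are initial segments. Then $c\in\U(a,b)$.

For (ii), take parallel copies $a,b$ of $\alpha,\beta$ missing $X$. If they are disjoint, take $c=\alpha$. Otherwise base them at an intersection point. All curves in $\U(a,b)$ miss $X$, and one of them is close to the point of $\alpha\beta$ nearest to $o$.
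\end{proof}

\section{Short curves stay bounded}\label{sec:short}

Estimates of the following kind, by counting lifts, appear in \cite{BHMMW} and \cite{BHW24}.

\begin{lemma}\label{lem:size}
For each $R$ there is $D$ such that:
\begin{enumerate}[(i)]
\item every inessential continuum $X$ of diameter $\leq R$ misses a curve at distance $\leq D$ from $o$;
\item every curve $c$ of size $\leq R$ is at distance $\leq D$ from $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarge $X$ to an inessential compact connected polygonal subsurface $N$ of diameter $\leq R+1$, with $q(\partial N)$ transverse to $o$. The number of lifts of $o$ meeting $N$ is bounded in terms of $R$. So it suffices to prove the following. If $\gamma$ is a polygonal curve transverse to $q(\partial N)$ and $m>0$ of its lifts meet $N$, then there is such a curve $\gamma'$, disjoint from $\gamma$, with fewer than $m$ lifts meeting $N$.

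The lifts of $\gamma$ are disjoint lines. Hence one of them, $\ell$, meets $N$ and bounds a closed half-plane $H$ in which $N$ meets no other lift. Let $Y=q(N\cap H)$. Since $q$ is injective on $N$, the component of $q^{-1}(\gamma\cup Y)$ containing $\ell$ consists of $\ell$ and the translates of $N\cap H$ under the stabiliser of $\ell$. Thus $\gamma\cup Y$ carries only powers of $\gamma$, and $Y$ touches $\gamma$ from one side only.

Take a thin regular neighbourhood of $\gamma\cup Y$, and cap off its null-homotopic boundary circles with discs. This gives an annulus with core $\gamma$. Let $\gamma'$ be its boundary circle on the side of $Y$. It can meet $q(N)$ only alongside those components of $q(N)\cap\gamma$ that do not come from $N\cap\ell$. So a lift of $\gamma'$ meets $N$ only if the neighbouring lift of $\gamma$ meets $N$ and is different from $\ell$, as required.

(ii) Passing to a parallel copy, we can assume that $c$ is polygonal and different from $o$. Write $c=x\cup y$, where the arc $y$ is disjoint from $o$. A lift of $x$ is inessential and has diameter at most twice the size of $c$. By (i), the arc $x$ is disjoint from a curve $\alpha$ with $d(o,\alpha)$ bounded in terms of $R$. By Corollary~\ref{cor:geodesics}(i), the curve $c$ is close to a geodesic from $\alpha$ to $o$.
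\end{proof}

\begin{lemma}\label{lem:incompatible}
Let $X,Y$ be incompatible continua of diameter $\leq R$ that miss curves $\alpha,\beta$, respectively. Then $(\alpha|\beta)$ is bounded in terms of $R$.
\end{lemma}

\begin{proof}
If $X$ is essential, then by Lemma~\ref{lem:basic}(iii) the curve $\alpha$ is disjoint from a curve of size $\leq R+1$. So $d(o,\alpha)$ is bounded by Lemma~\ref{lem:size}, and hence so is $(\alpha|\beta)$. The same applies to $Y$.

Otherwise, take $u\in X\cap gY$ and $v\in X\cap g'Y$ with $g\neq g'$. Join $u$ to $v$ by a polygonal arc $x$ close to $X$, and $g^{-1}u$ to $g'^{-1}v$ by a polygonal arc $y$ close to $Y$. These arcs are inessential and incompatible, and they miss $\alpha,\beta$, respectively. Lemma~\ref{lem:basic}(v) gives a curve of size $\leq2R+2$, which is close to $\alpha\beta$ by Corollary~\ref{cor:geodesics}(i). Now apply Lemma~\ref{lem:size}.
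\end{proof}

\section{Filling sequences go to infinity}\label{sec:filling}

\begin{defin}
A sequence of continua $(X_n)$ is \emph{filling} if $\diam X_n\to\infty$ and for each $R$ there is $R'$ with the following property. For all large $n$, no subcontinuum of $X_n$ of diameter $\geq R'$ misses an essential continuum of diameter $\leq R$.
\end{defin}

Subsequences of filling sequences are filling. So is any sequence of members of a filling family with diameters tending to infinity.

\begin{prop}\label{prop:escape}
If $(X_n)$ is filling and the curve $c_n$ misses $X_n$, then $d(o,c_n)\to\infty$.
\end{prop}

We will follow the argument of Kobayashi \cite{Kob} and Luo (see \cite{MM}) showing that the ordinary curve graph is unbounded. That argument uses the fact that a geodesic lamination not crossing an ending lamination must contain it. The next lemma is our substitute.

\begin{lemma}\label{lem:propagate}
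If $(X_n)$ is filling, $Z_n$ misses $X_n$ and $\diam Z_n\to\infty$, then $(Z_n)$ is filling.
\end{lemma}

\begin{proof}
Fix $R$, and let $R_1$ be the corresponding constant for $(X_n)$. Put $r=\diam S$ and $\rho=R+R_1+1$. Fix $z\in\St$. Let $A$ be the closed annulus between the circles of radii $r$ and $r+2\rho$ about $z$, and let $C$ be the circle of radius $r+\rho$. Choose $N\geq1$ so that, for every set $E$ of diameter $\leq R$, at most $N$ elements $g\in G$ satisfy $gE\cap A\neq\emptyset$. Choose $D>2(r+2\rho)$ so that every arc of diameter $D$ contains $N+1$ points at mutual distances $>2r$. We show that $D$ is a valid constant for $(Z_n)$ and $R$.

Take $n$ so large that the condition defining $R_1$ holds, $\diam X_n>2R_1$, and $X_n$ misses no essential continuum of diameter $\leq D+2(r+\rho)$. Suppose that a subcontinuum of $Z_n$ of diameter $\geq D$ misses an essential continuum $E$ of diameter $\leq R$. Close to it we find a polygonal arc $Z$ of diameter $D$ that misses both $E$ and $X_n$. By the choice of $n$, the arc $Z$ is inessential, so its translates are pairwise disjoint.

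By the choice of $D$, there are $N+1$ distinct translates of $Z$ that come within distance $r$ of $z$. Each is too large to lie inside the outer circle of $A$, so it contains an arc crossing $A$. These $N+1$ disjoint arcs cut $A$ into $N+1$ strips. In each strip choose a \emph{bridge}, that is, an arc of $C$ joining its two sides.

Suppose that a bridge meets a translate of $X_n$ at a point $x$. By Lemma~\ref{lem:basic}(i), that translate has a subcontinuum of diameter $\geq R_1$ through $x$, within distance $R_1$ of $x$. This subcontinuum meets some $gE$. The union of the two is connected, misses $Z$, and lies within distance $R_1+R<\rho$ of $x$. Hence $gE$ lies in the interior of the strip of that bridge. By the choice of $N$, this cannot happen in all $N+1$ strips.

So some bridge $b$ misses $X_n$. It joins two distinct translates $gZ,g'Z$. Then $gZ\cup b$ is an essential continuum of diameter $\leq D+2(r+\rho)$ that misses $X_n$. This contradicts the choice of $n$.
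\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Otherwise, after passing to a subsequence, $d(o,c_n)=k$ is constant. Choose a counterexample with $k$ minimal. Periods are essential continua and $(X_n)$ is filling, so the size of $c_n$ tends to infinity. In particular, $k>0$.

Let $c'_n$ be adjacent to $c_n$ and at distance $k-1$ from $o$. These two curves have at most one common point. Take a period of $c_n$ starting over that point, if there is one, and shorten it slightly at both ends. We get an arc $Z_n$ that misses $c'_n$ and $X_n$, with $\diam Z_n\to\infty$. By Lemma~\ref{lem:propagate}, the sequence $(Z_n)$ is filling. This contradicts the minimality of $k$.
\end{proof}

Conversely, boundary points give rise to filling sequences.

\begin{prop}\label{prop:converge}
Suppose that curves $\alpha_n$ converge to $\xi\in\partial\Cd$, that $X_n$ misses $\alpha_n$, and that $\diam X_n\to\infty$. Then $(X_n)$ is filling, and every sequence of curves $c_n$ missing $X_n$ converges to $\xi$.
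\end{prop}

\begin{proof}
Suppose that $(X_n)$ is not filling. After passing to a subsequence and to subcontinua, we can assume that the $X_n$ miss essential continua of bounded diameter. By Lemma~\ref{lem:basic}(iii), they miss curves $\gamma_n$ of bounded size. By Lemma~\ref{lem:size}, the distances $d(o,\gamma_n)$ are bounded.

Choose polygonal arcs $x_n$ close to $X_n$ that miss $\alpha_n$ and $\gamma_n$, with $\diam x_n\to\infty$. If $x_n$ is essential, then some curve is disjoint from both $\alpha_n$ and $\gamma_n$. Since $d(o,\alpha_n)\to\infty$, the arc $x_n$ is inessential for large $n$.

Fix $m$. Choose two disjoint parallel copies of $\alpha_m$, and two of $o$. Let $\varepsilon>0$ be smaller than the injectivity radius of $S$, and smaller than the distance between the two copies in each pair. For large $n$, the arc $x_n$ contains two points at distance $>\varepsilon$ whose projections are at distance $<\varepsilon$. So there is a geodesic segment $\sigma$ of length $<\varepsilon$ that is incompatible with $x_n$. It misses one of the copies $\alpha'_m$ of $\alpha_m$, and one of the copies $o'$ of $o$.

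By Lemma~\ref{lem:basic}(v), some curve $c$ is the union of a subarc of $q(x_n)$ and a subarc of $q(\sigma)$. By Corollary~\ref{cor:geodesics}(i), this one curve is at distance $\leq K$ both from a geodesic $\gamma_no'$ and from a geodesic $\alpha_n\alpha'_m$. The first fact bounds $d(o,c)$ independently of $m$ and $n$, and the second then bounds $(\alpha_n|\alpha_m)$. Since $m$ is arbitrary and $n$ is arbitrarily large, this contradicts $\alpha_n\to\xi$.

Thus $(X_n)$ is filling. Corollary~\ref{cor:geodesics}(ii) and Proposition~\ref{prop:escape} now give $(c_n|\alpha_n)\to\infty$.
\end{proof}

\section{Boundary points are ending foliations}\label{sec:boundary}

\begin{defin}
Fix $\xi\in\partial\Cd$. A sequence of continua $(Z_n)$ with bounded diameters is \emph{null} if there are curves $\alpha_n\to\xi$ such that $\alpha_n$ misses $Z_n$ for large $n$. Let $\F_\xi$ be the family of continua $Z$ for which the constant sequence is null.
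\end{defin}

The family $\F_\xi$ is $G$--invariant and closed under taking subcontinua. If $f\in\Homeo(S)$, then any lift of $f$ takes $\F_\xi$ to $\F_{f\xi}$.

By Lemma~\ref{lem:incompatible}, the $n$th terms of two null sequences are compatible for large $n$. Moreover, every sequence with diameters tending to $0$ is null. Indeed, for a fixed curve, every sufficiently small continuum misses one of two disjoint parallel copies of it.

\begin{lemma}\label{lem:null}
\leavevmode
\begin{enumerate}[(i)]
\item If $(Z_n^1),\ldots,(Z_n^k)$ are null and $Z_n=Z_n^1\cup\dots\cup Z_n^k$ is connected, then $(Z_n)$ is null, and $Z_n$ is inessential for large $n$.
\item If a null sequence $(Z_n)$ has a Hausdorff limit $Z$, then $Z\in\F_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We only use that each sequence $(Z_n^i)$ has bounded diameters and is eventually compatible with every null sequence. Choose curves $\alpha_n\to\xi$. Their sizes tend to infinity, by Lemma~\ref{lem:size}. For each $L$, choose a subarc $A_n(L)$ of diameter $L$ in a lift of $\alpha_n$. These arcs miss parallel copies of $\alpha_n$, so for fixed $L$ they form a null sequence. Hence, for $n$ large in terms of $L$, the arc $A_n(L)$ is inessential and compatible with all $Z_n^i$.

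Let $L$ tend slowly to infinity with $n$. Lemma~\ref{lem:basic}(ii) gives inessential subarcs $A_n$ that miss $Z_n$, with $\diam A_n\to\infty$. By Proposition~\ref{prop:converge}, the sequence $(A_n)$ is filling, so $Z_n$ is inessential for large $n$. By Lemma~\ref{lem:basic}(iv), there are curves missing both $A_n$ and $Z_n$. They converge to $\xi$, again by Proposition~\ref{prop:converge}.

(ii) By the proof of (i), it suffices to show that $Z$ is eventually compatible with every null sequence $(Y_n)$. Otherwise, along a subsequence, $Y_n$ meets $g_nZ$ and $g'_nZ$ with $g_n\neq g'_n$. Join $Y_n$ to $g_nZ_n$ and to $g'_nZ_n$ by segments $\sigma_n,\sigma'_n$ of length tending to $0$. The continuum $Y_n\cup\sigma_n\cup\sigma'_n\cup g_nZ_n$ meets $g'_nZ_n$, so it is essential. But its four parts form null sequences, which contradicts (i).
\end{proof}

\begin{prop}\label{prop:family}
The family $\F_\xi$ is filling, closed in the Hausdorff topology, and closed under finite connected unions. Every point of $\St$ lies in members of arbitrarily large diameter.
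\end{prop}

\begin{proof}
By Lemma~\ref{lem:null}(i), finite connected unions of members are members, and members are inessential. If a member $X$ met two translates $gY,g'Y$ of a member $Y$, then $X\cup gY$ would be essential. This gives (F1).

Given members $X_n$, we can choose curves $\alpha_n$ missing $X_n$ with $(\alpha_n|\xi)\geq n$. If the $X_n$ converge, then Lemma~\ref{lem:null}(ii) shows that the limit is a member. If $\diam X_n\to\infty$, then Proposition~\ref{prop:converge} shows that $(X_n)$ is filling, which gives (F3).

Finally, let $x\in\St$. Every curve is at distance $\leq2$ from a curve through $q(x)$, so there are curves $\alpha_n\to\xi$ through $q(x)$. For any $L$, subarcs of their lifts that contain $x$ and have diameter $L$ form a null sequence. The limit of a convergent subsequence is a member of diameter $L$ containing $x$. In particular, (F2) holds.
\end{proof}

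\begin{prop}\label{prop:point}
For every filling family $\F$ there is a unique $\xi\in\partial\Cd$ with $\F\subset\F_\xi$. Moreover, $\F_\xi$ consists of the continua compatible with all members of $\F$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:escape} and Corollary~\ref{cor:geodesics}(ii), there is a function $\varphi(L)\to\infty$ such that $(\alpha|\beta)\geq\varphi(L)$ whenever $\alpha$ and $\beta$ miss a common member of diameter $\geq L$.

Suppose now that $\alpha,\beta$ miss members $X,Y$, respectively, whose diameters are large in terms of $L$. By Lemma~\ref{lem:basic}(i), there is a subcontinuum $X'\subset X$ with diameter in $[L,2L]$. By Lemma~\ref{lem:basic}(ii), there is a subcontinuum $Y'\subset Y$ of diameter $\geq L$ that misses $X'$. By Lemma~\ref{lem:basic}(iv), some curve $\gamma$ misses both $X'$ and $Y'$. Then $(\alpha|\gamma),(\gamma|\beta)\geq\varphi(L)$, so by hyperbolicity $(\alpha|\beta)$ is at least $\varphi(L)$ minus a constant.

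Hence all sequences of curves that miss members with diameters tending to infinity converge to one point $\xi$. Such sequences exist by (F2) and Lemma~\ref{lem:basic}(iv). If $\F\subset\F_\eta$, then one of them converges to $\eta$, so that $\eta=\xi$.

Let $Z$ be compatible with all members of $\F$. By Lemma~\ref{lem:basic}(ii), it misses members $X_n$ with $\diam X_n\to\infty$. By (F3), it is inessential. Curves missing both $Z$ and $X_n$ converge to $\xi$, so $Z\in\F_\xi$. In particular, $\F\subset\F_\xi$. Conversely, every member of $\F_\xi$ is then compatible with all members of $\F$, by Proposition~\ref{prop:family}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:family} and~\ref{prop:point}, each $\F_\xi$ is filling, each filling family lies in some $\F_\xi$, and $\F_\xi\subset\F_\eta$ implies $\xi=\eta$. So $\xi\mapsto\F_\xi$ is an equivariant bijection onto the set of ending foliations.

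For a curve $\alpha$, let $\F_\alpha$ be the family of continua contained in lifts of $\alpha$. Let $x_n$ be curves or boundary points. We show that $x_n\to\xi$ if and only if $\F_{x_n}\to\F_\xi$. Since the boundary is metrisable, this will finish the proof. Note that any $X_n\in\F_{x_n}$ misses a curve $\beta_n$ that either is a parallel copy of $x_n$ or satisfies $(\beta_n|x_n)\geq n$. Along any subsequence, $\beta_n\to\xi$ if and only if $x_n\to\xi$.

If $x_n\to\xi$, then every convergent sequence of continua $X_j\in\F_{x_{n_j}}$ is therefore null. Its limit lies in $\F_\xi$ by Lemma~\ref{lem:null}(ii).

Conversely, suppose that $\F_{x_n}\to\F_\xi$. This property passes to subsequences, so it suffices to find a subsequence of $(x_n)$ converging to $\xi$. Fix $j$, and choose members of $\F_{x_n}$ with diameter in $[j,2j]$. After translating them, we can extract a Hausdorff limit $Z$, which lies in $\F_\xi$. Choose a curve $\alpha_j$ missing $Z$ with $(\alpha_j|\xi)\geq j$. It also misses all continua close to $Z$. In this way we get $n_j\to\infty$ and $X_j\in\F_{x_{n_j}}$ of diameter $\geq j$ missing $\alpha_j$. By Proposition~\ref{prop:converge}, the associated curves $\beta_{n_j}$ converge to $\xi$. Hence $x_{n_j}\to\xi$.
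\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
The first assertion is Proposition~\ref{prop:point}. Let $\F=\F_\xi$. Declare two points equivalent if they lie in a common member. By Proposition~\ref{prop:family}, this is a $G$--invariant equivalence relation, and we call its classes leaves. Members are inessential, so no leaf is preserved by a nontrivial element of $G$.

Let $Z$ be a continuum contained in a leaf. The translates of $Z$ lie in distinct leaves, so each member meets at most one of them. Thus $Z\in\F$ by Proposition~\ref{prop:point}. The remaining assertions are in Proposition~\ref{prop:family}.
\end{proof}

\section{Homeomorphisms preserve ending foliations}\label{sec:dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:dynamics}]
We use Gromov's classification of actions on geodesic hyperbolic spaces, which does not require properness (see \cite[\S3]{CCMT}). A parabolic isometry fixes exactly one boundary point, and a loxodromic one fixes exactly two. A group with unbounded orbits preserves a point or a pair of points in the boundary, or contains a nonabelian free group. By Theorem~\ref{thm:main}, it only remains to prove the growth assertion in (ii). Replacing $f$ by $f^{-1}$ exchanges its two halves.

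Let $\xi$ be the repelling point of $f$, and put $\F^s=\F_\xi$. Suppose that $\diam\tilde f^n(Z)\leq R$ for infinitely many $n>0$, and consider only these $n$. For every bounded sequence of curves $c_n$ we have $f^{-n}(c_n)\to\xi$.

Suppose that $Z$ is essential. By Lemma~\ref{lem:basic}(iii), there is a curve $c_n$ with a period so close to $\tilde f^n(Z)$ that $c_n$ has size $\leq R+1$ and $f^{-n}(c_n)$ has size $\leq\diam Z+1$. Both sequences are then bounded by Lemma~\ref{lem:size}(ii), which is impossible.

So $Z$ is inessential. By Lemma~\ref{lem:size}(i), the continua $\tilde f^n(Z)$ miss a bounded sequence of curves $c_n$. Then $Z$ misses the curves $f^{-n}(c_n)$, and hence $Z\in\F^s$.
\end{proof}

\begin{rem}\label{rem:wild}
By a theorem of Guih\'eneuf and Militon \cite{GM}, an isotopically trivial homeomorphism of the torus is elliptic on $\Cd$ exactly when it has bounded deviation in some rational direction. By Theorem~\ref{thm:dynamics}, all the others preserve an ending foliation.

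Here one cannot ask for a foliation in the usual sense. Consider a generic diffeomorphism in the $C^\infty$ closure of the set of conjugates of translations. Kocsard and Koropecki \cite{KK} proved that it preserves no topological foliation, and Einabadi \cite{Ein} proved that it is parabolic on $\Cd$. It therefore preserves exactly one ending foliation, and the leaves of the latter do not form a topological foliation.
\end{rem}

\end{document}
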